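# Oh's conjecture on Einstein real forms is false: the Hamiltonian volume minimizing real forms of complex quadrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oh conjectured in 1990 that a real form of a Kähler–Einstein manifold minimizes volume in its Hamiltonian isotopy class if it is Einstein with positive Ricci curvature. We disprove this using Gauss maps of hypersurfaces in spheres. We also determine exactly which real forms of complex quadrics are Hamiltonian volume minimizing. There are two new minimizers, one of which is $G_2(\mathbb R^4)\subset G_2(\mathbb C^4)$.

## 1. Introduction

A closed Lagrangian $L$ in a Kähler manifold is *Hamiltonian volume minimizing* if $\operatorname{vol}\phi(L)\ge\operatorname{vol}L$ for every Hamiltonian diffeomorphism $\phi$.

**Conjecture** (Oh [O], as stated in [IOS]). *Let $L$ be the fixed set of an anti-holomorphic involutive isometry of a Kähler–Einstein manifold. If $L$ is a compact Einstein manifold of positive Ricci curvature, then it is Hamiltonian volume minimizing.*

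Identify the quadric $Q_n$ with the Grassmannian of oriented 2-planes in $\mathbb R^{n+2}$. Give it the metric induced from $\Lambda^2\mathbb R^{n+2}$, which has Einstein constant $n$. Up to congruence, its real forms are
$$S^{p,q}=\{x\wedge y: x\in S^p\subset\mathbb R^{p+1},\ y\in S^q\subset(\mathbb R^{p+1})^\perp\}\cong(S^p\times S^q)/\pm1,$$
where $p+q=n$ and $0\le p\le q$. The involution is $[z':z'']\mapsto[\bar z':-\bar z'']$. Iriyeh, Sakai and Tasaki [IST, §6] asked which of these are Hamiltonian volume minimizing.

**Previous results.**

- Kleiner and Oh [O] proved the conjecture for $\mathbb RP^n\subset\mathbb CP^n$.
- The torus $S^{1,1}$ is minimizing [IOS]. So is the sphere $S^{0,n}$, by [GMZ] for even $n$ and [IST] in general.
- For $p\ge1$, $S^{p,q}$ is Hamiltonian stable exactly when $q-p\le2$ (see [MO, Table 1]).
- For the remaining stable forms, the best bound I know of is $\operatorname{vol}\phi(S^{p,q})\ge\operatorname{vol}S^n$ [IST].
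- Stable but non-minimizing Lagrangians were found by Viterbo [V] and Iriyeh–Ono [IO]. These are tori with nonzero mean curvature, so they do not bear on the conjecture.

**Theorem.** *Let $0\le p\le q$. Then $S^{p,q}\subset Q_{p+q}$ is Hamiltonian volume minimizing if and only if $p=0$ or $q\le2$. Moreover,*
$$\inf_\phi\ \operatorname{vol}\phi(S^{p,p})\big/\operatorname{vol}S^{p,p}=O\big((16/27)^{p/4}\big).$$

The form $S^{p,p}$ is Einstein with constant $p-1$. So **Oh's conjecture fails in $Q_{2p}$ for every $p\ge3$**, and by a factor exponential in $p$. It holds for $S^{2,2}=G_2(\mathbb R^4)$. For $S^{1,2}$ and $S^{2,2}$ the theorem improves the bound of [IST] by the sharp factors 2 and 3. Oh's separate conjecture on the Clifford torus is not addressed here.

**Method.** The starting point is the principle of Ma and Ohnita [MO, Prop. 2.1] that deforming a hypersurface of a sphere deforms its Gauss map in a Hamiltonian way. The form $S^{p,q}$ is the Gauss image of a Clifford hypersurface. We deform that hypersurface through real quadrics. The Gauss images stay embedded, and in the limit they break into two smaller real forms.

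The positive results follow the Kleiner–Oh scheme of combining a Crofton formula with an intersection bound. For $S^{1,2}$ we count only the intersection points of one Floer degree.

We use two standard facts.

**(A)** [O] Let $L\subset Q_n$ be a closed minimal Lagrangian. The second derivative of its volume along the flow of a Hamiltonian $H$ is $\int_L\big((\Delta f)^2-n|\nabla f|^2\big)$, where $f=H|_L$.

**(B)** [T, IST] Let $n\ge3$ and $p\le p'\le n/2$. Transverse congruent copies of $S^{p,n-p}$ and $S^{p',n-p'}$ meet in exactly $2p+2$ points. Their Floer homology over $\mathbb Z/2$ is defined, is Hamiltonian invariant, and has rank $2p+2$.

## 2. Breaking a real form in two

Put $N=n+2$. For an invertible indefinite symmetric $N\times N$ matrix $A$, let
$$\Sigma_A=\{x\in S^{n+1}:\langle Ax,x\rangle=0\},\qquad \nu=Ax/|Ax|,\qquad L_A=\{x\wedge\nu:x\in\Sigma_A\}.$$
For $A=\operatorname{diag}(I_{p+1},-I_{q+1})$ we have $L_A=S^{p,q}$.

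**Lemma 1.** *The Gauss map $x\mapsto x\wedge\nu$ is a Lagrangian embedding of $\Sigma_A/\pm1$. Along a smooth path of such matrices, the $L_A$ are Hamiltonian isotopic.*

*Proof.* Since $\langle\nu,dx\rangle=0$, the Kähler form pulls back to $\pm d\langle\nu,dx\rangle=0$, and the metric pulls back to $|dx|^2+|d\nu|^2$. So the map is a Lagrangian immersion.

Suppose that $x'\ne\pm x$ has the same image as $x$. The plane $\operatorname{span}(x,x')$ then contains $Ax$ and $Ax'$, so it is $A$-invariant, with eigenvalues $\lambda>0>\mu$. In an eigenbasis, $x\wedge Ax=(\mu-\lambda)x_1x_2\,e_1\wedge e_2$. But $x_1x_2$ has opposite signs on the two null lines. So $x$ and $x'$ give opposite orientations, a contradiction.

Along a path, parametrize the hypersurfaces equivariantly under $\pm1$. As in [MO], the variation form is exact: up to sign it is
$$\langle d\nu,\dot x\rangle-\langle\dot\nu,dx\rangle=d\langle\nu,\dot x\rangle.$$
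The primitive is even, so it descends to $\Sigma_A/\pm1$. An exact isotopy of closed embedded Lagrangians extends to an ambient Hamiltonian isotopy. ∎

Write $\mathbb R^N=\mathbb R^a\oplus\mathbb R^b\oplus\mathbb R^{q+1}$, with $a,b\ge1$ and $a+b=p+1$. For $\kappa\ge 1$ set $A_\kappa=\operatorname{diag}(\kappa^2I_a,\kappa^{-2}I_b,-I_{q+1})$. Define two real forms, using unit vectors, by
$$L^a=\{u\wedge y:u\in\mathbb R^a,\ y\perp\mathbb R^a\},\qquad L^b=\{v\wedge y:v\in\mathbb R^b,\ y\perp\mathbb R^b\}.$$

**Proposition 2.** *For every diffeomorphism $\psi$ of $Q_n$,*
$$\lim_{\kappa\to\infty}\operatorname{vol}\psi(L_{A_\kappa})=\operatorname{vol}\psi(L^a)+\operatorname{vol}\psi(L^b).$$

*Proof.* Take unit vectors $u,v,w$ in the three summands and $0\le s\le\pi/2$. Up to positive factors,
$$x=\kappa^{-1}\cos s\,u+\kappa\sin s\,v-w,\qquad \nu=\kappa\cos s\,u+\kappa^{-1}\sin s\,v+w.$$
With $R=\kappa-\kappa^{-1}$, the bivector $x\wedge\nu$ is a positive multiple of
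$$\cos s\,u\wedge w+\sin s\,v\wedge w-R\sin s\cos s\,u\wedge v.$$

On the half $s\le\pi/4$, put $z=R\sin s\in[0,R/\sqrt2]$ and $f=\tan s=z/\sqrt{R^2-z^2}$. Off a null set, this half is parametrized two-to-one by
$$\Psi_R(u,v,w,z)=\frac{u\wedge(w-zv)+f\,v\wedge w}{\sqrt{1+z^2+f^2}}.$$
The derivatives in $u,v,w$ are uniformly bounded. We have $0\le f'\le2\sqrt2/R$ and $zf'-f=f^3\le1$. Hence, for $R\ge1$,
$$|\partial_z\Psi_R|=\frac{\sqrt{1+f'^2+(zf'-f)^2}}{1+z^2+f^2}\le\frac{4}{1+z^2}.$$

As $R\to\infty$, $\Psi_R$ converges locally in $C^1$ to $u\wedge(w-zv)/\sqrt{1+z^2}$. This parametrizes $L^a$ two-to-one off a null set. Dominated convergence for the Jacobians of $\psi\circ\Psi_R$ gives the term $\operatorname{vol}\psi(L^a)$. The half $s\ge\pi/4$ gives the other term in the same way. ∎

## 3. The non-minimizing cases

Let $p\ge1$, $q\ge3$ and $k=p+1$, so that $N\ge2k$. Put
$$V_j=\operatorname{vol}S^{j-1,N-j-1}=\frac{2\pi^{N/2}}{\Gamma(j/2)\,\Gamma((N-j)/2)}.$$
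By §2, $S^{p,q}$ is not minimizing if $(V_a+V_b)/V_k<1$ for some $a+b=k$. By log-convexity of $\Gamma$, this ratio decreases as $N$ increases. The first values are:

| $k$ | $N$ | $(a,b)$ | $(V_a+V_b)/V_k$ |
|---|---|---|---|
| 2 | 6 | (1,1) | $8/(3\pi)$ |
| 3 | 7 | (1,2) | $11/12$ |
| 4 | 8 | (2,2) | $1$ |
| 4 | 9 | (2,2) | $4/5$ |

For $k\ge5$, $N=2k$ and $(a,b)=(2,k-2)$, the ratio is $(k-2+m_k)/k$, where $m_k=k\,\Gamma(k/2)^2/\Gamma(k-1)$. Here $m_5=15\pi/32$, $m_6=1$, and $m_{k+2}/m_k=(k+2)/(4k-4)<1$. So $m_k<2$ and the ratio is less than 1.

For $N=2k$ and $a=\lfloor k/2\rfloor$, Stirling's formula shows that the ratio is $O((16/27)^{k/4})$. This proves the estimate in the Theorem.

**The case $S^{3,3}$.** Here $a=b=2$, and the minimal Lagrangians $L^a,L^b\cong(S^1\times S^5)/\pm1$ have total volume exactly $\operatorname{vol}S^{3,3}$. By Proposition 2, it suffices to decrease their total volume by a single Hamiltonian flow.

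Let $e_1,e_2$ be an orthonormal basis of $\mathbb R^a$, and let $\pi_\Pi$ be the orthogonal projection onto a plane $\Pi$. Put
$$H(\Pi)=(|\pi_\Pi e_1|^2-|\pi_\Pi e_2|^2)\,\chi(|\pi_\Pi e_1|^2+|\pi_\Pi e_2|^2),\qquad\chi(s)=s^2-\tfrac s2+\tfrac12.$$

On $L^a$ we have $H=\cos2\theta$, where $\theta$ is the angle on $S^1$. By (A), the second variation is $\frac12(16-24)V_2=-4V_2$.

On $L^b$ we have $H=f=h\chi(s)$, where $h=y_1^2-y_2^2$, $s=y_1^2+y_2^2$ and $y\in S^5$. On $S^5$,
$$\Delta(hs^j)=4j(j+2)hs^{j-1}-(2j+2)(2j+6)hs^j,$$
and the mean of $h^2s^j$ is $1/((j+3)(j+4))$. Thus $-\Delta f=12h(5s^2-4s+1)$ and $-\Delta f-6f=9h(6s^2-5s+1)$. The second variation is the integral of their product:
$$108\left(\tfrac{30}{56}-\tfrac{49}{42}+\tfrac{31}{30}-\tfrac9{20}+\tfrac1{12}\right)V_2=\tfrac{27}7V_2.$$

The total is $-V_2/7<0$. This completes the "only if" part and the disproof of the conjecture. It remains to show that $S^{1,2}$ and $S^{2,2}$ are minimizing.

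## 4. The Crofton density

Let $L=S^{p,q}$. The isotropy group $SO(2)\times SO(n)$ acts on $T_xQ_n=\mathbb C^n$ by the matrices $e^{i\varphi}O$. Under this action every Lagrangian plane is equivalent to some $P=e^{i\Theta}\mathbb R^n$, with $\Theta=\operatorname{diag}(\theta_j)$.

The tangent planes of translates of $L$ through $x$ are $e^{i\varphi}(i\Pi\oplus\Pi^\perp)$, where $\Pi\subset\mathbb R^n$ has dimension $p$. The absolute determinant of orthonormal bases of such a plane and of $P$, taken together, is
$$|D|=\big|\det\big(\cos(\varphi-\Theta)\pi_\Pi+\sin(\varphi-\Theta)\pi_{\Pi^\perp}\big)\big|=2^{-n}|\det(e^{2i\varphi}-UR_\Pi)|,$$
where $U=e^{2i\Theta}$ and $R_\Pi=1-2\pi_\Pi$. Howard's Poincaré formula [H] gives a constant $C$ such that, for every closed Lagrangian $L'$,
$$\int_{SO(n+2)}\#(L'\cap gL)\,dg=C\int_{L'}K(T_xL'),\qquad K(P)=\mathbb E_\Pi\int_0^\pi|D|\,d\varphi.\tag{1}$$
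Here $dg$ and all expectations use invariant probability measures.

Formula (1) is the area formula for the projection $\{(g,x):x\in L'\cap gL\}\to SO(n+2)$. It therefore remains true if we count only a measurable subset of the intersections and restrict the integral defining $K$ accordingly.

We often use that the absolute value of a coordinate on $S^2$ is uniformly distributed on $[0,1]$.

## 5. The form $S^{1,2}$

Here $\Pi=\mathbb Rv$ with $v=(v_0,v_1,v_2)\in S^2$. With $w_j=v_j^2$ and $s_j=\sin(\varphi-\theta_j)$, we may take
$$D=-s_0s_1s_2\sum_jw_j\cot(\varphi-\theta_j).$$
Suppose that the $\theta_j$ are distinct mod $\pi$ and that all $w_j>0$. Then $D$ has exactly one zero, a simple one, between consecutive $\theta_j$. These zeros cut $\mathbb R/\pi\mathbb Z$ into three arcs $I_j\ni\theta_j$.

**Lemma 3.** $\mathbb E\int_{I_j}|D|\,d\varphi\le\frac13$.

*Proof.* Take $j=0$, and translate so that $\theta_1=-m$, $\theta_2=m$ and $\theta_0=\theta$, with $|\theta|<m<\pi/2$. With $y=w_1-w_2$,
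$$D=w_0\cos(\varphi-\theta)(\sin^2m-\sin^2\varphi)+\tfrac12\sin(\varphi-\theta)\big(y\sin2m-(1-w_0)\sin2\varphi\big).$$
In $[-m,m]$, $D$ is positive exactly on $I_0=(\alpha_-,\alpha_+)$. Let $\Lambda(m)=\mathbb E\int_{-m}^mD_+\,d\varphi$.

*Step 1: $\Lambda$ is nondecreasing.* Put
$$S=\int_{I_0}\cos(\varphi-\theta)\,d\varphi=\sum_\pm|\sin(\alpha_\pm-\theta)|,\qquad B=\int_{I_0}\sin(\varphi-\theta)\,d\varphi.$$
Then $\Lambda'=\sin2m\,\mathbb E[w_0S]+\cos2m\,\mathbb E[yB]$.

We have $y=(1-w_0)\cos\vartheta$, with $\vartheta$ uniform and independent of $w_0$. Integration by parts in $\vartheta$ gives $\mathbb E[yB]=\mathbb E[4w_1w_2\,\partial_yB]$, where
$$\partial_yB=\frac{\sin2m}2\sum_\pm\frac{\sin^2(\alpha_\pm-\theta)}{|D'(\alpha_\pm)|}.$$
At a zero of $D$ we have $|D'|=|s_0s_1s_2|\sum w_j/s_j^2\ge2|s_0|\sqrt{w_1w_2}$. Hence
$$0\le\mathbb E[yB]\le\sin2m\,\mathbb E[\sqrt{w_1w_2}\,S]\le\tfrac12\sin2m\,\mathbb E[(1-w_0)S].$$
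It follows that $\Lambda'\ge\frac12\sin2m\,\mathbb E[(3w_0-1)S]$.

Fix $\vartheta$ and differentiate $(1-w_0)^{-1}\sum w_j\cot(\alpha_\pm-\theta_j)=0$. This shows that $\partial\alpha_\pm/\partial w_0$ has the sign of $\cot(\alpha_\pm-\theta)$. So $S$ is nondecreasing in $w_0$. Since $\mathbb Ew_0=\frac13$, Chebyshev's covariance inequality gives $\Lambda'\ge0$.

*Step 2: $\Lambda(\pi/2)\le\frac13$.* For $m=\pi/2$, put $\varphi=\theta/2+u$ and $c=2\cos\theta/(1+\cos\theta)\in[0,1]$. Then
$$D=\cos(\theta/2+u)\,(r^2-\sin^2u),\qquad r^2=\cos^2(\theta/2)\,\big(1-c(1-w_0)\big).$$
Since $\cos^2(\theta/2)=1/(2-c)$, we get
$$\Lambda(\pi/2)=\tfrac43\cos(\theta/2)\,\mathbb Er^3=\frac{\mathbb E\,(1-c(1-w_0))^{3/2}}{3(1-c/2)^2}.$$
By the binomial series, the numerator is $1-c+\sum_{j\ge2}a_jc^j$ with all $a_j\ge0$. Setting $c=1$ gives $\sum a_j=\mathbb Ew_0^{3/2}=\frac14$. So the numerator is at most $(1-c/2)^2$. ∎

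The tangent planes of $L=S^{1,2}$ correspond to $m=\pi/2$, $\theta=0$. There $D=\cos\varphi\,(w_0-\sin^2\varphi)$ and $K=\frac23$. So (1) and (B) give $C\operatorname{vol}L=6$.

We now use Seidel's gradings [S]. The quadric $Q_3$ is simply connected and $c_1(Q_3)$ is divisible by 3. Doubling a disc by the involution shows that all Maslov indices on $L$ are divisible by 3. Hence the bundle of Lagrangian Grassmannians has a threefold Maslov cover to which $L$ lifts. Hamiltonian isotopies, and in particular $Spin(5)$, act on this cover.

A transverse pair of lifted planes has a locally constant degree in $\mathbb Z/3$. When one plane is rotated by $e^{i\varphi}$, the degree changes by one at each simple crossing, always in the same direction. Floer homology is graded by this degree and is invariant as a graded group.

Let $L'=\phi(L)$. By (B), $HF(L',L)$ has rank 4, so it has rank at least 2 in some degree $k$. Thus, for almost every $g\in Spin(5)$, the set $L'\cap gL$ contains at least two points of degree $k$.

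At $x\in L'$, the lifted tangent planes of the translates form one orbit of a connected isotropy group. So they are given by a continuous lift of the family parametrized by $(\varphi,v)\in\mathbb R\times S^2$.

Suppose that the $\theta_j$ are distinct mod $\pi$. The three arcs $I_j$ then carry three different degrees. The degree of $I_j$ is the degree at $(\theta_j,v)$, which is locally constant where $v_j\ne0$. It is also unchanged across $v_j=0$, because the other two degrees are. So degree $k$ corresponds to one fixed $j$, and by Lemma 3 its Crofton density is at most $\frac13$. By Fatou's lemma, the same bound holds when some $\theta_j$ coincide.

The restricted form of (1) now gives $2\le\frac C3\operatorname{vol}L'$. That is, $\operatorname{vol}L'\ge\operatorname{vol}L$. ∎

## 6. The form $S^{2,2}$

We show that $K(P)\le K(TL)$ for every Lagrangian plane $P$. Then (1) and (B) give
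$$CK(TL)\operatorname{vol}\phi(L)\ge6=CK(TL)\operatorname{vol}L,$$
which finishes the proof of the Theorem.

Shift $\varphi$ so that $U=\operatorname{diag}(u_1,\dots,u_4)$ has determinant 1, and put $x_i=\operatorname{Re}(u_1u_{i+1})$. We will see that $K$ is a continuous function of $x\in[-1,1]^3$.

The vertices $\pm(1,1,1)$ correspond to tangent planes of $S^{0,4}$, and the other six vertices to tangent planes of $L$. Since $\operatorname{vol}L=3\operatorname{vol}S^4$, (1) and (B) show that $K=K(TL)$ at all eight vertices.

For a function $f$ on the cube, let $\hat f$ be the multi-affine function with the same vertex values. We must prove $K\le\hat K$. By continuity and symmetry we may assume $-1<x_1<x_2<x_3<1$.

### 6.1 Reduction to $3\times3$ matrices

**Lemma 4.** *Let $M\in SU(4)$, and let $\Lambda^2M$ have eigenvalues $e^{\pm i\gamma_j}$, with $0\le\gamma_1\le\gamma_2\le\gamma_3\le\pi$. Put $y_j=\cos\gamma_j$, and let $E_1,E_2,E_3$ be their elementary symmetric functions. Then*
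$$\frac18\int_0^{2\pi}|\det(e^{i\psi}-M)|\,d\psi=2+E_2+\int_0^{y_2}\frac{\prod_j(t-y_j)}{(1-t^2)^{3/2}}\,dt.$$

*Proof.* Put $A_\pm=(\gamma_2\pm\gamma_1)/2$. Up to a common sign and complex conjugation, the eigenvalues of $M$ are $e^{i(\gamma_3/2\pm A_+)}$ and $e^{i(-\gamma_3/2\pm A_-)}$. So we may take the integrand to be $4|f|$, where
$$f=\big(\cos(\psi-\gamma_3/2)-\cos A_+\big)\big(\cos(\psi+\gamma_3/2)-\cos A_-\big).$$
We have $\int f=\pi E_1$. The function $f$ is negative exactly on the two disjoint arcs $|\psi\mp\gamma_3/2|<A_\pm$. Its integrals over them are
$$y_3(A_\pm-\sin A_\pm\cos A_\pm)-2\cos A_\mp(\sin A_\pm-A_\pm\cos A_\pm),$$
with sum $\gamma_2E_1-(2+y_1y_3)\sin\gamma_2$. So the left side of the lemma equals $E_1\arcsin y_2+(2+y_1y_3)\sqrt{1-y_2^2}$. This is the value at $t=y_2$ of
$$E_1\arcsin t+\frac{2-t^2-tE_1+E_2-tE_3}{\sqrt{1-t^2}}.$$
That function equals $2+E_2$ at $0$, and its derivative is the stated integrand. ∎

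Apply the lemma to $M=UR_\Pi$. A uniform 2-plane $\Pi$ corresponds to independent uniform unit vectors $a\in\Lambda^+$ and $b\in\Lambda^-$, and
$$\Lambda^2R_\Pi=(2aa^T-1)\oplus(2bb^T-1).$$
Put $X=\operatorname{diag}(x_i)$ and $W=\sqrt{1-X^2}$. After multiplying the standard basis vectors of $\Lambda^-$ by $\pm i$, we have $\Lambda^2U=\left(\begin{smallmatrix}X&-W\\W&X\end{smallmatrix}\right)$.

So $\Lambda^2M$ is the product of the reflection $-\left(\begin{smallmatrix}X&W\\W&-X\end{smallmatrix}\right)$ and the reflection fixing $a^\perp\oplus\mathbb Rb$. Hence the $y_j$ are the eigenvalues of the compression
$$Y=-\begin{pmatrix}X&W\\W&-X\end{pmatrix}\Big|_{a^\perp\oplus\mathbb Rb}.$$
Define $H_t(x)=\mathbb E[\det(t-Y)\,1_{t<y_2}]$. We show in §6.2 that $\mathbb E\det(t-Y)$ is multi-affine in $x$. By Lemma 4, it therefore suffices to prove
$$\int_{-1}^1(H_t-\hat H_t)(1-t^2)^{-3/2}\,dt\le0.\tag{2}$$

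### 6.2 The quadratic form in $b$

Fix a generic pair $(t,a)$. Put
$$\rho=\tfrac{1-t}2,\qquad\sigma=\tfrac{1+t}2,\qquad w_i=a_i^2,\qquad d_i=\tfrac{1-x_i}{1+x_i},\qquad\delta_i=\rho d_i/\sigma.$$
The interpolation weights of the vertices are:

- $\lambda_0=\prod\frac{1+x_i}2$ at $(1,1,1)$, and $\lambda_i=\lambda_0d_i$ where only the $i$th entry is $-1$;
- $\mu_0=\prod\frac{1-x_i}2$ at $(-1,-1,-1)$, and $\mu_i=\mu_0/d_i$ where only the $i$th entry is $1$.

Let $Z=(t+X)|_{a^\perp}$ and $\ell=-2\det Z$. Extend $Z^{-1}$ by zero on $a$, and put $\Gamma=-\frac12(t-X-WZ^{-1}W)$. By Schur complements, $\det(t-Y)=\Phi(b):=\ell\,b^T\Gamma b$.

The form $\left(\begin{smallmatrix}t+X&W\\W&2z+t-X\end{smallmatrix}\right)$ on $a^\perp\oplus\mathbb R^3$ has determinant $8\det Z\det(z-\Gamma)$. Taking the other Schur complement gives
$$\ell\det(z-\Gamma)=-\sum_iw_i(2z+t-x_i)\prod_{j\ne i}\big(z(t+x_j)-2\rho\sigma\big).$$
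This is multi-affine in $x$. Evaluating at the vertices, with $\xi=z-\rho$ and $\eta=z+\sigma$, we find that it equals
$$-c_0\xi^3+c_1\xi^2\eta+c_2\xi\eta^2-c_3\eta^3,\tag{3}$$
where
$$c_0=8\sigma^2\lambda_0,\quad c_1=8\sigma\sum_{i=1}^3\lambda_i(\rho-w_i),\quad c_2=8\rho\sum_{i=1}^3\mu_i(\sigma-w_i),\quad c_3=8\rho^2\mu_0.$$
In particular,
$$\mathbb E_b\Phi=-\rho c_0+(\rho-\tfrac13)c_1-(\sigma-\tfrac13)c_2+\sigma c_3$$
is multi-affine, as claimed.

Comparing coefficients shows that (3) equals $-c_0\prod_k(\xi-g_k\eta)$, where the $g_k$ are the roots of
$$\rho+\sum_i\frac{w_i\delta_i}{g-\delta_i}=0.\tag{4}$$
They satisfy $\delta_1>g_1>\delta_2>g_2>\delta_3$ and $g_3=-r<0$. Thus
$$c_1=c_0(g_1+g_2-r),\qquad c_2=c_0\big(r(g_1+g_2)-g_1g_2\big),\qquad c_3=c_0g_1g_2r,\tag{5}$$
and in an eigenbasis of $\Gamma$,
$$\Phi=-c_0\sum_kb_k^2(\rho+\sigma g_k)\prod_{j\ne k}(1-g_j).\tag{6}$$

The index of $Z$ equals the number of $g_k$ exceeding 1. Indeed, $t+x_i<0$ exactly when $\delta_i>1$. By interlacing the two numbers differ by at most one, and they have the same parity because $2\det Z=c_0\prod(1-g_k)$.

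Now $t<y_2$ means that $t-Y$ has index at least 2. Therefore $H_t=\mathbb E_aF$, where
$$F=\begin{cases}0,&g_1\le1,\\ \mathbb E_b\Phi_+,&g_2\le1\le g_1,\\ \mathbb E_b\Phi,&g_2\ge1.\end{cases}$$

### 6.3 A piecewise linear upper bound

Let $h(s)=\mathbb E(s-b_1^2)_+=\frac23s^{3/2}$ for $s\in[0,1]$. Note that $h(s)\ge s-\frac13$. Define
$$\tilde F=h(\rho)(c_1)_++h(\sigma)(c_2)_+-(\sigma-\tfrac13)c_2+\sigma c_3.$$
Using (5) and (6), regard $F$ and $\tilde F$ as functions of independent variables $c_0>0$, $g_1\ge g_2\ge0$ and $r\ge0$. Put $G=F-\mathbb E_b\Phi$ and $\tilde G=\tilde F-\mathbb E_b\Phi$.

Let $*$ denote the symmetry
$$(\rho,\sigma,c_0,g_1,g_2,r)\mapsto(\sigma,\rho,c_3,1/g_2,1/g_1,1/r),$$
which corresponds to $(t,x)\mapsto(-t,-x)$. It exchanges $c_j$ with $c_{3-j}$, $\Phi$ with $-\Phi$, $F$ with $G$, and $\tilde F$ with $\tilde G$. So it preserves $F-\tilde F$.

**Lemma 5.** *Let $\beta(g)=\min\{g/350,\ 1/(3\sqrt g)\}$ and*
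$$e=c_0\,\beta(g_1)\min(g_1,r)\,1_{\{g_1>1,\ \sigma<1/9\}}.$$
*Then $F\le\tilde F+e+e^*$.*

*Proof.* Normalize $c_0=1$.

*(i) If $g_1\le1$ or $g_2\ge1$, then $F\le\tilde F$.* By symmetry assume $g_1\le1$, so that $F=0$. If $c_2\ge0$, then $\tilde F\ge0$ is clear. If $c_2<0$, then $r<g_2$, so $c_1\ge g_1\ge g_1g_2\ge|c_2|$. Hence $\tilde F\ge(h(\rho)+\sigma-\frac13)|c_2|\ge0$.

From now on let $g_2<1<g=g_1$, and put $v=g\beta(g)1_{\sigma<1/9}$.

*(ii) If $r=0$, then $F\le\tilde F$.* As functions of $g_2\in[0,1]$, $F$ is convex and $\tilde F$ is affine. At $g_2=1$ use (i). At $g_2=0$ we have $\Phi=-\rho+g(\rho-b_1^2)$, so $F\le gh(\rho)=\tilde F$.

*(iii) If $g_2=0$ and $r=g$, then $F\le\tilde F+v$.* Put $\varepsilon=1/g$ and $\zeta=b_1^2+b_3^2$, and write $b_1^2-b_3^2=\zeta\cos\theta$. Then $F=g^2J(\varepsilon)$ and $\tilde F=g^2J(0)$, where
$$J(\varepsilon)=\mathbb E\big(\rho(1-\varepsilon^2)-\zeta(1+\varepsilon\cos\theta)\big)_+.$$
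Here $\theta$ is uniform, and $\zeta$ is independent of it with density $f(\zeta)=\frac12(1-\zeta)^{-1/2}1_{0<\zeta<1}$.

Let $z=\rho(1-\varepsilon^2)/(1+\varepsilon\cos\theta)$. Differentiating and then integrating by parts in $\theta$ gives
$$J'=\varepsilon\,\mathbb E_\theta\Big[\frac{z^2f(z)\sin^2\theta}{1+\varepsilon\cos\theta}-2\rho\,\mathbb P(\zeta<z)\Big].$$
Substitute $(1+\varepsilon\cos\theta)(1-\varepsilon\cos\vartheta)=1-\varepsilon^2$. Then $1-z=\sigma+\rho\varepsilon\cos\vartheta$, and, with $\vartheta$ uniform,
$$J'=\varepsilon\rho^2\sqrt{1-\varepsilon^2}\ \mathbb E_\vartheta\big[f(z)\sin^2\vartheta-2\,\mathbb P(\zeta<z)/z\big].$$

Let $m=\max(\sigma,\rho\varepsilon)$. The ratio $\mathbb P(\zeta<z)/z$ equals $1/(1+\sqrt{1-z})$ for $z\le1$ and $1/z$ otherwise. So it is at least $1/(1+\sqrt{2m})$. Also,
$$\mathbb E_\vartheta[f(z)\sin^2\vartheta]=\frac1{2\pi}\int_{|u|<1,\ \sigma+\rho\varepsilon u>0}\sqrt{\frac{1-u^2}{\sigma+\rho\varepsilon u}}\,du\le\frac{\sqrt2}{\pi\sqrt m}.$$
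For $m=\sigma$ this follows from $\sigma+\rho\varepsilon u\ge\sigma(1-|u|)$. For $m=\rho\varepsilon$ it follows from $\int_0^2u^{-1/2}du=2\sqrt2$.

Since $\sqrt2(3+\sqrt2)<2\pi$, these two bounds give
$$J'\le\tfrac{\sqrt2}\pi\,\varepsilon\rho^2\,(m^{-1/2}-3)_+.$$
So $J'\le0$ if $\sigma\ge\frac19$. In all cases,
$$J(\varepsilon)-J(0)\le\frac{\sqrt2}\pi\int_0^{\rho\varepsilon}(\sqrt s-3s)_+\,ds\le\frac{\sqrt2}\pi\min\Big\{\frac1{162},\frac23\varepsilon^{3/2}\Big\}\le\frac{\beta(g)}g.$$

*(iv) If $r=g+g_2$, then $F\le\tilde F+v$.* Put $y=g_2$, and write $G(y,r)=\mathbb E(-\Phi)_+$. This function is convex in $y$ and vanishes at $y=1$. At $y=0$ we have $\partial_r(-\Phi)=b_1^2+(g-1)(\sigma-b_2^2)$. Using (iii),
$$\begin{aligned}G(y,g+y)&\le(1-y)\,G(0,g+y)\\&\le(1-y)\big(h(\sigma)g^2+\rho+v\big)+y\big(\tfrac13+(g-1)h(\sigma)\big).\end{aligned}$$
Since $\rho+h(\sigma)\ge\frac23$, this is at most $h(\sigma)(g^2+gy+y^2)+\rho+v=\tilde G+v$.

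*(v) General $r$.* As functions of $r$, $F$ is convex and $e+e^*$ is concave. The function $\tilde F$ is affine except for corners at $r_1=g_1g_2/(g_1+g_2)$ and $r_2=g_1+g_2$. So $F-\tilde F-e-e^*$ is convex on each of $[0,r_1]$, $[r_1,r_2]$ and $[r_2,\infty)$.

It is nonpositive at $0$ by (ii), at $r_2$ by (iv), and at $r_1$ by (iv) and symmetry. Its asymptotic slope is nonpositive by (ii) and symmetry. Hence it is nonpositive everywhere. ∎

### 6.4 Absorbing the error

At $(1,1,1)$ we have $y_2=-1$, so $H_t=0$. At the vertex with weight $\lambda_i$, the eigenvalues of $Y$ are $-1$, $1-2w_i$ and $1-2b_i^2$. There
$$\det(t-Y)1_{t<y_2}=8\sigma(\rho-w_i)_+(\rho-b_i^2)_+.$$
The symmetry $*$ handles the other four vertices. We obtain $\hat H_t-\mathbb E_a\tilde F=s+s^*$, where
$$s=8\sigma h(\rho)\,\mathbb E\Big[\sum\lambda_i(\rho-w_i)_+-\Big(\sum\lambda_i(\rho-w_i)\Big)_+\Big].$$
By Lemma 5 and symmetry, (2) follows from
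$$\int_0^1\mathbb E_ae\,(\rho\sigma)^{-3/2}d\rho\le\int_0^1s\,(\rho\sigma)^{-3/2}d\rho.\tag{7}$$

*The right side of (7).* Since $\lambda_1\ge\lambda_2$, subadditivity of $(\cdot)_+$ gives
$$s\ge8\lambda_2\sigma h(\rho)\,\mathbb E\big[(\rho-w_1)_++(\rho-w_2)_+-(2\rho-w_1-w_2)_+\big].$$
Also $\int_0^1\sigma^{-1/2}(\rho-w)_+\,d\rho=\frac43(1-w)^{3/2}$. So the right side is at least
$$8\lambda_2\cdot\frac{16}9\Big[\mathbb E(1-w_1)^{3/2}-\mathbb E\Big(\frac{1+w_3}2\Big)^{3/2}\Big]\ge8\lambda_2\cdot\frac{16}9\Big[\frac{3\pi}{16}-\sqrt{\frac23\cdot\frac7{15}}\Big]>8\lambda_2\cdot0.05.$$
The middle step uses the Cauchy–Schwarz inequality.

*The left side of (7).* Suppose that $g_1\in[\tau,2\tau]$. Equation (4) gives
$$\rho(1-2\tau/\delta_1)\le w_1\le\rho+\sigma\delta_2/\tau.$$
For the lower bound, drop the positive terms $i=2,3$. For the upper bound, use $w_1\le\rho+(1-w_1)\delta_2/(g_1-\delta_2)$. Since $\sqrt{w_1}$ is uniform on $[0,1]$ and $\sigma\delta_2=\rho d_2$,
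$$\mathbb P\big(g_1\in[\tau,2\tau]\big)\le\frac{d_2}{2\tau}+\frac{2\tau}{\delta_1}.$$

Moreover, $g_1g_2r=\sigma\delta_1\delta_2\delta_3/\rho$ and $g_2>\delta_3$. So on this event $\min(g_1,r)\le\min(2\tau,\ d_2\delta_1/\tau)$. Hence
$$\mathbb E\big[\min(g_1,r)\,1_{g_1\in[\tau,2\tau]}\big]\le3d_2.$$

Now sum over $\tau=2^j$, $j\ge0$. Treating $j\le3$ and $j\ge4$ separately,
$$\sum_{j\ge0}\ \sup_{[2^j,2^{j+1}]}\beta\le\frac{30}{350}+\frac{1/12}{1-2^{-1/2}}<\frac25.$$
Therefore $\mathbb E_ae\le\frac65c_0d_2\,1_{\sigma<1/9}=8\lambda_2\cdot\frac65\sigma^2\,1_{\sigma<1/9}$. The left side of (7) is thus at most
$$8\lambda_2\cdot\frac65\cdot\Big(\frac98\Big)^{3/2}\cdot\frac2{81}<8\lambda_2\cdot0.04.$$

This proves (7), hence (2), and completes the proof of the Theorem. ∎

## References

- [GMZ] H. Gluck, F. Morgan, W. Ziller, *Calibrated geometries in Grassmann manifolds*, Comment. Math. Helv. 64 (1989).
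- [H] R. Howard, *The kinematic formula in Riemannian homogeneous spaces*, Mem. Amer. Math. Soc. 106 (1993), no. 509.
- [IO] H. Iriyeh, H. Ono, *Almost all standard Lagrangian tori in $\mathbb C^n$ are not Hamiltonian volume minimizing*, arXiv:1408.5576.
- [IOS] H. Iriyeh, H. Ono, T. Sakai, *Integral geometry and Hamiltonian volume minimizing property of a totally geodesic Lagrangian torus in $S^2\times S^2$*, Proc. Japan Acad. Ser. A 79 (2003); arXiv:math/0310432.
- [IST] H. Iriyeh, T. Sakai, H. Tasaki, *Lagrangian Floer homology of a pair of real forms in Hermitian symmetric spaces of compact type*, J. Math. Soc. Japan 65 (2013); arXiv:1108.0260.
- [MO] H. Ma, Y. Ohnita, *On Lagrangian submanifolds in complex hyperquadrics and isoparametric hypersurfaces in spheres*, Math. Z. 261 (2009); arXiv:0705.0694.
- [O] Y.-G. Oh, *Second variation and stabilities of minimal Lagrangian submanifolds in Kähler manifolds*, Invent. Math. 101 (1990), 501–519.
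- [S] P. Seidel, *Graded Lagrangian submanifolds*, Bull. Soc. Math. France 128 (2000).
- [T] H. Tasaki, *The intersection of two real forms in the complex hyperquadric*, Tohoku Math. J. 62 (2010).
- [V] C. Viterbo, *Metric and isoperimetric problems in symplectic geometry*, J. Amer. Math. Soc. 13 (2000), 411–431.
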